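\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ol}{\overline}
\newcommand{\del}{\partial}
\newcommand{\gr}{\nabla}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\jy}{\langle y\rangle}
\numberwithin{equation}{section}

\title{The half-space theorem for anisotropic minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
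We determine the elliptic parametric integrands on $\R^3$ for which the half-space theorem of Hoffman and Meeks is valid.
Let $F$ be a smooth elliptic integrand and let $e$ be a unit vector.
We show that planes are the only connected, oriented, properly immersed $F$-minimal surfaces in $\{x\cdot e\ge 0\}$ if and only if
\[
D^2F(-e)=\lambda\,D^2F(e)\quad\text{for some }\lambda>0.
\]
When this condition fails, the half-space contains a nonplanar, properly immersed $F$-minimal disc without branch points.
Thus the theorem holds in all directions exactly when $F$ is even up to a linear term, and it fails for integrands arbitrarily close to area.
The construction reduces the equation to a first-order system of Vekua type and combines the similarity principle with a Riemann--Hilbert deformation.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the position in $\R^3$ of unbounded critical points of the anisotropic area
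\begin{equation}\label{area}
\int_\Sigma F(\nu)\,dA,
\end{equation}
where $\Sigma$ is an oriented immersed surface with unit normal $\nu$.
We call these critical points $F$-minimal, and we consider the following half-space problem: if $\Sigma$ is $F$-minimal, connected, properly immersed without boundary, and contained in a half-space, must it be a plane?
For the area, $F(\nu)=|\nu|$, the answer is yes by a theorem of Hoffman and Meeks \cite{HM90}.
Their hypotheses leave little room.
Jorge and Xavier \cite{JX80} found complete nonplanar minimal surfaces in a slab, and Alarc\'on and L\'opez \cite{AL12} found proper ones in every wedge of angle greater than $\pi$.
The proof in \cite{HM90} is a comparison with catenoids, and barrier arguments have since given half-space theorems for other classes of surfaces; see \cite{ST95}, \cite{B10} and \cite{M13}.

Several rigidity theorems for minimal surfaces are known to hold for general elliptic integrands.
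Jenkins \cite{J61} proved that entire $F$-minimal graphs in $\R^3$ are planes, White \cite{W91} treated stable surfaces of quadratic area growth, and Du, Mooney, Yang and Zhu \cite{DMYZ} proved a Bernstein theorem for graphs over a half-space with linear boundary values.
We refer to \cite{CL23} and \cite{DR26} for further background.
To our knowledge, the half-space problem for general integrands has remained unanswered.

We answer it here for every integrand and every half-space.
Throughout, $F\in C^\infty(\R^3\setminus\{0\})$ is positive and satisfies
\begin{align}
&F(tx)=tF(x)\quad\text{for all }t>0, \label{homog}\\
&A(\nu):=D^2F(\nu)\ \text{ is positive definite on }\nu^\perp\text{ for all }\nu\in S^2. \label{ellip}
\end{align}
We do not assume that $F$ is even.
By \eqref{homog}, $A(\nu)\nu=0$, and we write $A(\nu)^{-1}$ for the inverse on $\nu^\perp$.
The Euler--Lagrange equation of \eqref{area} is (see \cite{CL23})
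\begin{equation}\label{EL}
\tr\big(A(\nu)\,d\nu\big)=0 .
\end{equation}

\begin{rem}
If $\Sigma$ is $F$-minimal and $f$ is a smooth function on an open subset of $\R^3$, then \eqref{EL} gives
\begin{equation}\label{restr}
\tr\big(A(\nu)\gr^2_\Sigma f\big)=\tr\big(A(\nu)D^2f\big).
\end{equation}
A nearly horizontal sheet of $\Sigma$ is therefore governed by one of the two planar operators $\tr(A(\pm e_3)D^2)$, according to its orientation.
Neither has a nonconstant positive supersolution on $\R^2$.
A planar operator with variable coefficients can have one, as the examples of Gilbarg and Serrin \cite{GS56} show.
Our surfaces imitate such an operator by turning over infinitely many times.
\end{rem}

To construct them, we first prove a deformation theorem for compact discs and then iterate it against a family of barriers.
This scheme is the Riemann--Hilbert method, developed for minimal surfaces by Alarc\'on and Forstneri\v c \cite{AF15} and by Alarc\'on, Drinovec Drnov\v sek, Forstneri\v c and L\'opez \cite{ADFL19}.
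Those papers work with holomorphic null curves, which are not available for a general $F$.

We write $D_t=\{|z|<t\}\subset\C$ and $D=D_1$.
In Section \ref{tools} we define a class $\cD$ of $C^1$ immersions $X:\ol D\to\R^3$.
Its members are smooth in $D$ and $F$-minimal for the orientation induced by $X$, and it contains arbitrarily small flat discs with any given center and normal.
Our first theorem attaches a small saddle, with prescribed \emph{oriented} normal, at every boundary point of such a disc.

\begin{thm}\label{deform}
There are constants $\kappa_0>0$ and $C_0\ge1$, depending only on $F$, with the following property.
Let $X\in\cD$ and $0<\kappa\le\kappa_0$.
For $\zeta\in\del D$, let $\nu_\zeta\in S^2$, $r_\zeta>0$, and a quadratic form $Q_\zeta$ on $\nu_\zeta^\perp$ depend continuously on $\zeta$ and satisfy
\begin{equation}\label{data}
\tr\big(A(\nu_\zeta)Q_\zeta\big)=0,\qquad r_\zeta|Q_\zeta|\le\kappa .
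\end{equation}
Then for any $\eta>0$ and $t_0\in(0,1)$ there are $Y\in\cD$ and $t_1\in(t_0,1)$ such that
\begin{equation}\label{close}
\|Y-X\|_{C^1(\ol D_{t_0})}<\eta,\qquad \|Y-X\|_{C^0(\ol D_{t_1})}<\eta,
\end{equation}
and such that for each $\zeta\in\del D$ and $t\in[t_1,1]$ there are $w\in\nu_\zeta^\perp$ and $h\in\R$ with
\begin{align}
&|Y(t\zeta)-X(\zeta)-w-h\nu_\zeta|<\eta, \label{model}\\
&|w|\le C_0r_\zeta,\qquad \big|h-\tfrac12Q_\zeta(w)\big|\le C_0\kappa|Q_\zeta|r_\zeta^2, \label{saddle}\\
&|w|\ge r_\zeta/C_0\quad\text{if }t=1. \label{rim}
\end{align}
\end{thm}

Iterating Theorem \ref{deform}, with the two orientations in turn, leads to our main result.

\begin{thm}\label{counter}
Let $F$ satisfy \eqref{homog} and \eqref{ellip}, and let $e\in S^2$.
Assume that $A(e)$ and $A(-e)$ are not proportional.
Then there is a smooth, proper, nonplanar $F$-minimal immersion $X:D\to\R^3$ with $X\cdot e>0$.
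\end{thm}

The hypothesis cannot be weakened.
This follows from a barrier argument of the usual kind, which gives the next theorem.

\begin{thm}\label{half}
Let $F$ satisfy \eqref{homog} and \eqref{ellip}, and let $e\in S^2$.
Assume that $A(e)$ and $A(-e)$ are proportional.
Then every connected, properly immersed $F$-minimal surface without boundary in $\{x\cdot e\ge0\}$ is a plane orthogonal to $e$.
\end{thm}

Adding a linear function to $F$ does not change \eqref{EL}.
Up to this ambiguity, the half-space theorem characterizes even integrands.

\begin{cor}\label{even}
The conclusion of Theorem \ref{half} holds for all $e\in S^2$ if and only if $F$ is the sum of an even function and a linear function.
\end{cor}

\begin{rem}
For small $\eps\ne0$, the real-analytic integrand
\[
F(x)=|x|+\eps\,\frac{x_3(x_1^2-x_2^2)}{|x|^2}
\]
satisfies \eqref{ellip}, and $A(\pm e_3)=\operatorname{diag}(1\pm2\eps,1\mp2\eps,0)$.
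So the Hoffman--Meeks theorem is destroyed by perturbations of the area that are arbitrarily small in $C^\infty(S^2)$.
Since the hypothesis of Theorem \ref{counter} is the same for $e$ and $-e$, we also obtain two disjoint, nonplanar, properly immersed $F$-minimal discs.
For the area this is excluded by the strong half-space theorem of \cite{HM90}.
\end{rem}

Here is the plan of the paper.
Section \ref{barriers} constructs a foliation of the half-space by graphs which, at each point, are strictly $F$-mean convex for at least one orientation.
In Section \ref{push} we use this foliation to deduce Theorem \ref{counter} from Theorem \ref{deform}.
Section \ref{tools} contains a Weierstrass representation for $F$-minimal discs and the version of the similarity principle that we need.
Theorem \ref{deform} is proved in Section \ref{deformProof}.
Theorem \ref{half} and Corollary \ref{even} are proved in Section \ref{halfProof}.

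\section{Barriers and their dilates}\label{barriers}

In this section and the next, we assume the hypothesis of Theorem \ref{counter}.
After a rotation, $e=e_3$.
We write $x=(x',x_3)$, $H=\{x_3>0\}$, and $\jy=(1+|y|^2)^{1/2}$ for $y\in\R^2$.
Constants $c,C>0$ depend only on $F$ and $e$.
Set
\[
L_\pm=\sum_{i,j\le2}A_{ij}(\pm e_3)\,\del_{ij}.
\]

\begin{lem}\label{psi}
There are $\gamma>0$ and a smooth positive function $\psi$ on $\R^2\setminus\{0\}$, homogeneous of degree $-\gamma$, such that $\min(L_+\psi,L_-\psi)<0$ everywhere.
\end{lem}

\begin{proof}
The statement is unaffected by linear changes of variables and by multiplying either operator by a positive constant.
Diagonalizing the two matrices simultaneously and rescaling one coordinate, we may assume that
\[
L_\pm=\Delta\pm k(\del_{11}-\del_{22}),\qquad 0<k<1 .
\]
In polar coordinates, let $f=\log r+\eps\cos4\theta$ with $\eps>0$. Then
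\[
r^2\max(L_+f,L_-f)=-16\eps\cos4\theta+k\,|2\cos2\theta+O(\eps)| .
\]
This is positive where $\cos4\theta<0$.
Elsewhere $\cos^22\theta\ge\frac12$, so it is positive there too once $\eps$ is small.
Put $\psi=\exp(-\gamma f)$.
Since $L_\pm\psi=-\gamma\psi\,(L_\pm f+O(\gamma r^{-2}))$, any small $\gamma>0$ will do.
\end{proof}

For a positive function $m$ on $\R^2$, we introduce the upward normal of its graph and two normalized mean curvatures,
\begin{equation}\label{tau}
\nu(y)=\frac{(-\gr m(y),1)}{\sqrt{1+|\gr m(y)|^2}},\qquad
\tau_\pm(y)=-\frac{\jy^2}{m(y)}\sum_{i,j\le2}A_{ij}(\pm\nu(y))\,\del_{ij}m(y).
\end{equation}

\begin{lem}\label{mLem}
There are $m\in C^\infty(\R^2)$ and $c_0>0$ such that $0<m\le1$, $y\cdot\gr m\le0$, and
\begin{align}
&|D^jm|\le Cm\jy^{-j}\quad(j=1,2,3),\qquad |\tau_\pm|+\jy|\gr\tau_\pm|\le C, \label{mBds}\\
&\max(\tau_+,\tau_-)\ge2c_0 . \label{good}
\end{align}
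\end{lem}

\begin{proof}
Let $p(y)=b-|y|^2$, with $b$ so large that $p\ge\psi+1$ for $1\le|y|\le2$.
Take a smooth concave function $\Theta$ on $\R$ with $\Theta(t)=t$ for $t\le-1$ and $\Theta(t)=0$ for $t\ge1$.
Define
\[
m_0=p+\Theta(\psi-p)\ \text{ for }|y|\le2,\qquad m_0=\psi\ \text{ for }|y|\ge1 .
\]
The definitions agree on the overlap, and $m_0=p$ near the origin.
For $|y|\le2$ we have
\[
\gr m_0=(1-\Theta')\gr p+\Theta'\gr\psi,\qquad L_\pm m_0\le(1-\Theta')L_\pm p+\Theta'L_\pm\psi ,
\]
where $0\le\Theta'\le1$ and $L_\pm p<0$.
Hence $m_0$ is nonincreasing along rays, it is positive, and $\min(L_+m_0,L_-m_0)<0$ on $\R^2$.
By homogeneity at infinity,
\[
|D^jm_0|\le Cm_0\jy^{-j},\qquad \min(L_+m_0,L_-m_0)\le-c\,m_0\jy^{-2}.
\]
Now let $m=\delta m_0$.
The matrix $\jy^2D^2m/m$ is bounded and does not depend on $\delta$, while $\nu\to e_3$ uniformly as $\delta\to0$.
So \eqref{good} holds for small $\delta$.
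The bounds for $\tau_\pm$ follow from those for $m$.
\end{proof}

The dilates of the graph of $m$ foliate $H$.
Indeed, for fixed $x'$ the function $R\mapsto R\,m(x'/R)$ tends to $0$ as $R\to0$ and to $\infty$ as $R\to\infty$.
Its derivative is $m(y)-y\cdot\gr m(y)$ with $y=x'/R$, and this lies between $m(y)$ and $Cm(y)$.

\begin{defn}
For $x\in H$, define $\rho(x)\in\R$ and $y(x)\in\R^2$ by
\[
x=R\,\big(y,m(y)\big),\qquad R=\exp\rho .
\]
We also write $\tau_\pm(x)$ for $\tau_\pm(y(x))$.
\end{defn}

These functions are smooth on $H$, and the computation above gives
\begin{equation}\label{rhoProp}
\rho(tx)=\rho(x)+\log t,\qquad y(tx)=y(x),\qquad c\le x_3\,\del_3\rho\le1 .
\end{equation}
If $R\ge|x'|$, then $x_3\ge R\min_{|y|\le1}m$. Consequently,
\begin{equation}\label{rhoUp}
\rho(x)\le\log|x|+C\quad\text{in }H .
\end{equation}

\section{The push and scale argument}\label{push}

We postpone the proof of Theorem \ref{deform} and show first how it implies Theorem \ref{counter}.
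By \eqref{rhoUp}, it is enough to drive $\rho$ to infinity along the boundary of a disc.
The level sets of $\rho$ are not compact, so the gain at each step has to be uniform on all of $H$.
We achieve this by scaling the saddles with their position.

\begin{lem}\label{onePass}
There are $c_1,\eps_0>0$ with the following property.
Fix a sign $\sigma\in\{+,-\}$ and $0<\eps\le\eps_0$, and let $X\in\cD$ take values in $H$.
For any $\eta>0$ and $t_0\in(0,1)$ there are $Y\in\cD$ with values in $H$ and $t_1\in(t_0,1)$ such that \eqref{close} holds and, for all $\zeta\in\del D$,
\begin{align}
&\rho(Y(t\zeta))\ge\rho(X(\zeta))-C\eps^3\quad\text{for }t_1\le t\le1, \label{loss}\\
&|\tau_\pm(Y(\zeta))-\tau_\pm(X(\zeta))|\le C\eps, \label{drift}\\
&\rho(Y(\zeta))\ge\rho(X(\zeta))+c_1\eps^2\quad\text{if }\tau_\sigma(X(\zeta))\ge c_0. \label{gain}
\end{align}
\end{lem}

\begin{proof}
Write $X(\zeta)=R(y,m(y))$, and set $\tau=\tau_\sigma(y)$ and $\chi=\min\{1,\max\{\eps,\tau/c_0\}\}$.
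We choose
\begin{gather*}
\nu_\zeta=\sigma\nu(y),\qquad r_\zeta=\eps\chi R\jy,\\
Q_\zeta(w)=\frac{\sigma}{R\sqrt{1+|\gr m(y)|^2}}\Big[D^2m(y)(w',w')+\frac{\tau\,m(y)}{2\jy^2}\,A(\nu_\zeta)^{-1}w\cdot w\Big].
\end{gather*}
By \eqref{tau}, $\tr(A(\nu_\zeta)Q_\zeta)=0$.
By \eqref{mBds}, $|Q_\zeta|\le Cm(y)R^{-1}\jy^{-2}$.
So \eqref{data} holds with $\kappa=C\eps$, and Theorem \ref{deform} applies if $\eps_0$ is small.

We first estimate $\rho$ at a point $x^*=X(\zeta)+w+h\nu_\zeta$, where $w$ and $h$ satisfy \eqref{saddle}.
By \eqref{rhoProp} and the way the data scale, we may take $R=1$. Then
\[
|w|\le C\eps\chi\jy,\qquad h=\tfrac12Q_\zeta(w)+O(\eps^3m(y)),\qquad |h|\le C\eps^2m(y).
\]
The horizontal displacement $d=(x^*)'-y$ therefore satisfies $|d|\le C\eps\jy$ and $|d-w'|\le C\eps^2\jy$.
By \eqref{mBds}, $m$ is comparable to $m(y)$ on the segment from $y$ to $y+d$.
Taylor's formula gives
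\begin{align*}
x_3^*-m(y+d)&=(-\gr m(y),1)\cdot(w+h\nu_\zeta)-\tfrac12D^2m(y)(d,d)+O(\eps^3m(y))\\
&=\sigma h\sqrt{1+|\gr m(y)|^2}-\tfrac12D^2m(y)(w',w')+O(\eps^3m(y))\\
&=m(y)\Big[\frac{\tau}{4\jy^2}\,A(\nu_\zeta)^{-1}w\cdot w+O(\eps^3)\Big].
\end{align*}
The bracket is always $O(\eps^2)$.
It is at least $-C\eps^3$, because $\chi=\eps$ when $\tau<0$.
If $\tau\ge c_0$ and \eqref{rim} holds, then $\chi=1$ and the bracket is at least $c\eps^2$.
Now $\rho$ vanishes at $(y+d,m(y+d))$.
Integrating the last inequality in \eqref{rhoProp} vertically, we find that $\rho(x^*)$ obeys the same three bounds as the bracket.
In particular $|y(x^*)-y|\le C\eps\jy$, so $|\tau_\pm(x^*)-\tau_\pm(y)|\le C\eps$ by \eqref{mBds}.

This proves \eqref{loss}--\eqref{gain} with $x^*$ in place of $Y$.
All the points $x^*$ lie in a compact subset of $H$ that does not depend on $\eta$.
We may decrease $\eta$, and then the lemma follows from \eqref{close} and \eqref{model} after adjusting the constants.
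\end{proof}

For $X\in\cD$ with values in $H$, let $\mu(X)=\min_{\del D}\rho\circ X$.
Using both orientations, we can raise $\mu$ by a fixed amount.

\begin{lem}\label{twoPass}
There is $c_2>0$ with the following property.
Let $X\in\cD$ take values in $H$, and assume that $\rho\circ X>\mu(X)-1$ on $\ol D\setminus D_{t_0}$.
For any $\eta>0$ there is $Y\in\cD$ with values in $H$ such that
\[
\|Y-X\|_{C^1(\ol D_{t_0})}<\eta,\qquad \rho\circ Y>\mu(X)-1\ \text{ on }\ol D\setminus D_{t_0},\qquad \mu(Y)\ge\mu(X)+c_2 .
\]
\end{lem}

\begin{proof}
With $C$ as in Lemma \ref{onePass}, fix $\eps\le\eps_0$ such that $C\eps\le\min(c_0,c_1/2)$ and $2C\eps^3<1$.
Apply that lemma to $X$ with $\sigma=+$ to get $\tilde Y$, and then to $\tilde Y$ with $\sigma=-$ to get $Y$.
If the two approximation parameters are small, then \eqref{close} and \eqref{loss} give the first two assertions.

Let $\zeta\in\del D$.
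If $\tau_+(X(\zeta))\ge c_0$, then \eqref{gain} applies in the first step.
Otherwise $\tau_-(X(\zeta))\ge2c_0$ by \eqref{good}.
Then $\tau_-(\tilde Y(\zeta))\ge c_0$ by \eqref{drift}, and \eqref{gain} applies in the second step.
In either case $\rho(Y(\zeta))\ge\rho(X(\zeta))+c_1\eps^2-C\eps^3$, so we may take $c_2=c_1\eps^2/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Let $X_0\in\cD$ be a small flat vertical disc in $H$.
Given $X_j$, choose $t_j\in(1-2^{-j},1)$, larger than the previous radii, such that $\rho\circ X_j>\mu(X_j)-1$ on $\ol D\setminus D_{t_j}$.
Choose $\delta_j>0$ such that every map $Z$ with $\|Z-X_j\|_{C^1(\ol D_{t_j})}\le\delta_j$ is an immersion of $\ol D_{t_j}$ into $H$ and satisfies $|\rho\circ Z-\rho\circ X_j|<1$ there.
For $j=0$ we also require that the tangent plane of $Z$ at the origin is not horizontal.
Let $X_{j+1}$ be given by Lemma \ref{twoPass}, with radius $t_j$ and $\eta=2^{-j-1}\min_{i\le j}\delta_i$.

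The sequence converges in $C^1_{\rm loc}(D)$ to a map $X$ with $\|X-X_j\|_{C^1(\ol D_{t_j})}\le\delta_j$ for every $j$.
Thus $X$ is a $C^1$ immersion into $H$.
Locally, in rotated coordinates, $X$ and the $X_j$ with $j$ large are upward oriented graphs of functions $u$ and $u_j$, and $u_j\to u$ in $C^1$.
Each $u_j$ solves $\di Df(\gr u_j)=0$, where $f(p)=F(-p,1)$, so $u$ is a weak solution of the same equation.
Since $f$ is smooth and $D^2f>0$, $C^1$ weak solutions are smooth \cite{GT01}.
Hence $X$ is a smooth $F$-minimal immersion.

For $t_j\le|z|\le t_{j+1}$ we have
\[
\rho(X(z))>\rho(X_{j+1}(z))-1>\mu(X_j)-2\ge\mu(X_0)+jc_2-2 .
\]
By \eqref{rhoUp}, $|X(z)|\to\infty$ as $|z|\to1$, so $X$ is proper.
If its image were contained in a plane, it would be open and closed in that plane.
The whole plane would then lie in $H$ and be horizontal, contrary to the choice of $\delta_0$.
\end{proof}

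\section{Analytic tools}\label{tools}

From here on, $F$ is any integrand satisfying \eqref{homog} and \eqref{ellip}, and $c,C$ depend only on $F$.
We first represent $F$-minimal discs by a pair of polynomials and a zero-free solution of a first-order equation.
We then show how to correct that solution when the polynomials are changed near the boundary.
Dot products and quadratic forms are extended complex bilinearly to $\C^3$.

\subsection{A Weierstrass representation}

The use of quasiconformal properties of the Gauss map in this setting goes back to \cite{J61}.
We choose conformal structures in which the Gauss map becomes holomorphic.
Points of $\C^2\setminus\{0\}$ are written $\Psi=(u,v)$.

\begin{lem}\label{WLem}
There are smooth maps $N$, $W$, $B$ from $\C^2\setminus\{0\}$ to $S^2$, $\C^3\setminus\{0\}$, $\C$, respectively, with the following properties.
\begin{enumerate}[\rm(a)]
\item $N(\lambda\Psi)=N(\Psi)$ and $W(\lambda\Psi)=\lambda^2W(\Psi)$ for $\lambda\in\C\setminus\{0\}$, and $N$ induces a diffeomorphism $\C P^1\to S^2$.
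\item $N\cdot W=0$, $A(N)^{-1}W\cdot W=0$, and $\im W\times\re W$ is a positive multiple of $N$.
\item $\ol\del W=\ol{B\,(u\,dv-v\,du)}\;\ol W$, and $|B(\Psi)|\le C|\Psi|^{-2}$.
\item $\del(DF\circ N)$ takes values in the line spanned by $\ol W$.
\item For $|\Phi|\le|\Psi|/2$,
\[
N(\Psi)\cdot W(\Psi+\Phi)=\Lambda_\Psi(\Phi)+O(|\Phi|^2).
\]
Here $\Lambda_\Psi$ is complex linear and continuous in $\Psi$, and $|\Lambda_\Psi(\Phi)|\ge c|\Psi||\Phi|$ when $\Phi$ is Hermitian orthogonal to $\Psi$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{ellip}, $A$ defines a Riemannian metric on $S^2$.
By uniformization, there is a conformal diffeomorphism $N$ from the Riemann sphere, with coordinate $g=v/u$, onto $S^2$ with this metric.
Let $\xi=DF\circ N$, so that $d\xi=A(N)\,dN$.
The vectors $\xi_g$ and $\xi_{\bar g}$ form a basis of $N^\perp\otimes\C$, and conformality means that
\[
N_{\bar g}\cdot\xi_{\bar g}=A(N)^{-1}\xi_{\bar g}\cdot\xi_{\bar g}=0 .
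\]
Differentiating $N\cdot\xi_{\bar g}=0$, we obtain
\begin{equation}\label{xiSecond}
N\cdot\xi_{\bar g\bar g}=0,\qquad N\cdot\xi_{g\bar g}=-A(N)N_{\bar g}\cdot N_g<0 .
\end{equation}

Set $W_0=u^2(1+|g|^2)^2\xi_{\bar g}$.
In the coordinate $\tilde g=1/g$ this equals $-v^2(1+|\tilde g|^2)^2\xi_{\bar{\tilde g}}$.
So $W_0$ is smooth and nonzero on all of $\C^2\setminus\{0\}$.
By \eqref{xiSecond}, there are unique $(0,1)$-forms $\alpha$ and $\alpha'$ with
\[
\ol\del W_0=\alpha\,W_0+\alpha'\,\ol{W_0}.
\]
The formulas in the two charts show that $\alpha$ is the pullback of a smooth $(0,1)$-form on the Riemann sphere, and that $\alpha'$ is a multiple of $\ol{u\,dv-v\,du}$.
On the Riemann sphere every smooth $(0,1)$-form is $\ol\del$-exact.
Write $\alpha=\ol\del k$ and put $W=\exp(-k)W_0$.

Then (a), (c) and (d) hold, the bound on $B$ being a consequence of homogeneity.
The first two identities in (b) are clear.
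The vector $\im W\times\re W$ is a nonzero multiple of $N$ with constant sign.
This sign is reversed if we start from $g\mapsto N(\bar g)$, so we may assume it is positive.

Finally, consider the differential of $\Phi\mapsto N(\Psi)\cdot W(\Psi+\Phi)$ at $0$.
It is complex linear by (b) and (c), it vanishes on $\Psi$ by (a) and (b), and it is nonzero by \eqref{xiSecond}.
Now (e) follows from homogeneity and compactness.
\end{proof}

For a holomorphic map $\Psi$ into $\C^2\setminus\{0\}$, set
\[
\beta_\Psi=B(\Psi)\det(\Psi,\Psi'),\qquad \Psi^\#=\frac{|\det(\Psi,\Psi')|}{|\Psi|^2}.
\]
Then $|\beta_\Psi|\le C\Psi^\#$.
The spherical derivative $\Psi^\#$ is unchanged when $\Psi$ is multiplied by a nonzero holomorphic function.

\begin{lem}\label{rep}
Let $\Psi:\C\to\C^2$ be a polynomial map without zeros in $\ol D$.
Let $\vp\in C(\ol D)$ have no zeros and satisfy
\begin{equation}\label{Vekua}
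\vp_{\bar z}=\beta_\Psi\,\ol\vp\quad\text{in }D
\end{equation}
in the sense of distributions.
Then there is a $C^1$ immersion $X:\ol D\to\R^3$, unique up to translation, with
\begin{equation}\label{Xz}
X_z=\vp\,W(\Psi).
\end{equation}
It is smooth and $F$-minimal in $D$, and its oriented normal is $N(\Psi)$.
\end{lem}

\begin{proof}
By elliptic regularity, $\vp$ is smooth in $D$.
By Lemma \ref{WLem}(c),
\[
\big(\vp\,W(\Psi)\big)_{\bar z}=\beta_\Psi\ol\vp\,W+\ol{\beta_\Psi}\,\vp\,\ol W,
\]
which is real.
Hence the form $2\re(\vp W(\Psi)\,dz)$ is closed, and we let $X$ be a primitive.
By Lemma \ref{WLem}(b), $X$ is an immersion with oriented normal $\nu=N(\Psi)$.
The endomorphism $A(\nu)\,d\nu$ sends $X_z$ to $(DF\circ\nu)_z$, and this is a multiple of $X_{\bar z}$ by Lemma \ref{WLem}(d).
So its matrix in the basis $X_z,X_{\bar z}$ has zero diagonal, which gives \eqref{EL}.
\end{proof}

\begin{defn}
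The class $\cD$ consists of the immersions given by Lemma \ref{rep}.
We call $(\Psi,\vp)$ the data of $X$.
\end{defn}

Constant data give the flat discs mentioned in the introduction.

\subsection{A weighted Cauchy kernel}

For $f\in L^\infty(D)$, define
\[
T_1f(z)=\frac1\pi\int_D\frac{f(\omega)}{z-\omega}\,dA(\omega),\qquad
T_2f(z)=\frac1\pi\int_DK(z,\omega)f(\omega)\,dA(\omega),
\]
where $K$ is the classical weighted kernel
\[
K(z,\omega)=\frac{1-|\omega|^2}{(z-\omega)(1-\ol\omega z)}=\frac1{z-\omega}+\frac{\ol\omega}{1-\ol\omega z}.
\]
The Cauchy transform $T_1$ maps $L^\infty(D)$ boundedly into $C^{1/2}(\C)$.
Moreover, $T_1f$ vanishes at infinity and $(T_1f)_{\bar z}=f\mathbf 1_D$; see \cite[Chapter I]{V62}.
The second term of $K$ is holomorphic in $z\in D$, and it contributes a conjugate Cauchy transform evaluated at $1/\ol z$ and divided by $z$.
So $T_2$ maps $L^\infty(D)$ boundedly into $C^{1/2}(\ol D)$, and $(T_2f)_{\bar z}=f$ in $D$.

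The advantage of $T_2$ is that it stays bounded on thin boundary layers.
For $f\ge0$, write
\[
\cI[f](z)=\frac1\pi\int_D|K(z,\omega)|f(\omega)\,dA(\omega).
\]
Since $|1-\ol\omega z|\ge\max\{1-|\omega|,|z-\omega|\}$ for $z\in\ol D$, we have
\begin{equation}\label{KBd}
|K(z,\omega)|\le\min\Big\{\frac2{|z-\omega|},\ \frac{2(1-|\omega|)}{|z-\omega|^2}\Big\}.
\end{equation}

\begin{lem}\label{kernel}
As $n\to\infty$, the following hold.
\begin{enumerate}[\rm(a)]
\item If $f_n\ge0$ are uniformly bounded and tend to $0$ pointwise in $D$, then $\cI[f_n]\to0$ uniformly on $\ol D$.
\item The functions $\cI[\,n|\omega|^n]$ are bounded on $\ol D$ by an absolute constant, and they tend to $0$ locally uniformly in $D$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{KBd} and H\"older's inequality, $\cI[f]\le C\|f\|_{L^3}$, which proves (a).

For (b), the disc $|\omega-z|\le1/n$ contributes a bounded amount, by the first bound in \eqref{KBd}.
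On any circle $|\omega|=t$, the integral of $|z-\omega|^{-2}$ over the part outside this disc is at most $Cn$.
So the remaining contribution is at most
\[
Cn^2\int_0^1t^n(1-t)\,dt\le C .
\]
If $|z|\le t'<t''<1$, then $D_{t''}$ contributes $O(n(t'')^n)$.
Its complement contributes at most a constant, depending on $t''-t'$, times $n\int_0^1t^n(1-t)\,dt$.
Both quantities tend to zero.
\end{proof}

\subsection{The similarity principle near a given solution}

The similarity principle of Bers and Vekua writes solutions of equations such as \eqref{Vekua} as holomorphic functions times exponentials \cite[Chapter III]{V62}.
We use the same device to compare solutions of two different equations.
The exponential form is what prevents branch points.

\begin{lem}\label{sim}
Let $(\Psi,\vp)$ be the data of an element of $\cD$, and put $\beta=\beta_\Psi$.
Let $\beta_n\in L^\infty(D)$, and assume that $\cI[|\beta_n-\beta|]\to0$ pointwise in $D$.
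Then there are $s_n\in C(\ol D)$ such that $\vp_n=\vp\exp(s_n)$ solves $(\vp_n)_{\bar z}=\beta_n\ol{\vp_n}$ in $D$, and
\begin{equation}\label{sBd}
|s_n|\le\cI[|\beta_n-\beta|]+o(1)\quad\text{uniformly on }\ol D .
\end{equation}
\end{lem}

\begin{proof}
Let $q=\ol\vp/\vp$, and consider the equation
\begin{equation}\label{fixed}
s=T_1\big[\beta q\,(\exp(\ol s-s)-1)\big]+T_2\big[(\beta_n-\beta)\,q\exp(\ol s-s)\big].
\end{equation}
Since $|\exp(\ol s-s)|=1$, the right side is a continuous map of $C(\ol D)$ into a compact subset of itself.
By Schauder's theorem, \eqref{fixed} has a solution $s_n$.
Then $(s_n)_{\bar z}=\beta_nq\exp(\ol{s_n}-s_n)-\beta q$.
Together with $\vp_{\bar z}=\beta q\vp$, this gives the equation for $\vp_n$.

The second term in \eqref{fixed} is bounded in modulus by $\cI[|\beta_n-\beta|]$.
It remains to show that the first term, which we call $\sigma_n$, tends to zero uniformly.
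The $\sigma_n$ are bounded in $C^{1/2}(\ol D)$.
Let $\sigma$ be the uniform limit of a subsequence.
Along this subsequence $s_n\to\sigma$ pointwise in $D$, so dominated convergence gives
\[
\sigma=T_1\big[\beta q\,(\exp(\ol\sigma-\sigma)-1)\big].
\]
This formula extends $\sigma$ to $\C$, with $\sigma\to0$ at infinity and $|\sigma_{\bar z}|\le2|\beta||\sigma|\mathbf 1_D$.
Write $\sigma_{\bar z}=f\sigma$ with $f$ bounded and supported in $\ol D$.
Then $\sigma\exp(-T_1f)$ is entire and vanishes at infinity.
Hence $\sigma=0$.
\end{proof}

\section{The proof of Theorem \ref{deform}}\label{deformProof}

The proof has two steps.
We first turn the normal along the boundary while hardly moving the disc, and then we attach saddles tangent to the new disc.
The steps are kept apart for a reason.
In the first, the correction $s_n$ is only bounded.
In the second it has to be small, because its imaginary part changes the shape of the saddles.

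Let $(\Psi,\vp)$ be the data of $X$, with $\Psi=(u,v)$.
Constants denoted by $C_1$ may depend on these data and on the auxiliary functions chosen below, but never on the integer $n$.
We shall use the following observation twice.

\begin{rem}\label{Laurent}
Every continuous $\Phi_0:\del D\to\C^2$ is a uniform limit of Laurent polynomials $\Phi$ with $\det(\Psi,\Phi)\ne0$ on $\del D$.
Indeed, we may assume that $\Phi_0$ is smooth, so that the curve $\det(\Psi,\Phi_0)$ has measure zero in $\C$.
Adding a suitable small constant multiple of $(-\ol v,\ol u)/|\Psi|^2$ to $\Phi_0$ moves this curve off the origin.
We then apply Fej\'er's theorem.
\end{rem}

\begin{lem}\label{turn}
Let $\zeta\mapsto\nu_\zeta\in S^2$ be continuous on $\del D$, and let $\eta>0$ and $t_0\in(0,1)$.
There is $\tilde X\in\cD$ with
\[
\|\tilde X-X\|_{C^1(\ol D_{t_0})}<\eta,\qquad\|\tilde X-X\|_{C^0(\ol D)}<\eta,
\]
whose normal at each $\zeta\in\del D$ is within $\eta$ of $\nu_\zeta$.
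\end{lem}

\begin{proof}
The fibration $N$ has connected fibers, so $\nu_\zeta=N(\Phi_0(\zeta))$ for some continuous loop $\Phi_0$.
Approximate $\Phi_0$ as in Remark \ref{Laurent}, and multiply the result by a large constant.
This gives a Laurent polynomial $\Phi$ with $\det(\Psi,\Phi)\ne0$ on $\del D$ and
\[
\big|N\big(\Psi(\zeta)+\lambda\Phi(\zeta)\big)-\nu_\zeta\big|<\eta\quad\text{whenever }|\zeta|=|\lambda|=1 .
\]
For large $n$, the map $\Psi_n=\Psi+z^n\Phi$ is a polynomial, and $\Psi_n\to\Psi$ locally uniformly in $D$.
Since $\Psi$ and $\Phi$ are linearly independent near $\del D$, we have $C_1^{-1}\le|\Psi_n|\le C_1$ on $\ol D$ for large $n$.
Therefore
\[
|\beta_{\Psi_n}-\beta_\Psi|\le f_n+C_1n|z|^n,
\]
where the $f_n$ are uniformly bounded and tend to $0$ pointwise in $D$.

By Lemmas \ref{kernel} and \ref{sim}, there are data $(\Psi_n,\vp\exp(s_n))$ with $|s_n|\le C_1$ and $s_n\to0$ locally uniformly in $D$.
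Let $X_n\in\cD$ have these data, with $X_n(0)=X(0)$.
By \eqref{Xz}, $X_n\to X$ in $C^1_{\rm loc}(D)$, and the $X_n$ are uniformly Lipschitz.
So they also converge uniformly on $\ol D$.
We take $\tilde X=X_n$ with $n$ large.
\end{proof}

\begin{lem}\label{tangent}
Theorem \ref{deform} holds when $\nu_\zeta=N(\Psi(\zeta))$ for all $\zeta\in\del D$.
\end{lem}

\begin{proof}
Let $\eta'>0$ be small, to be fixed at the end.

\smallskip
\noindent\emph{The model saddles.}
For $\zeta\in\del D$, define $a_0(\zeta)>0$ and $E_\zeta\in\C^3$ by
\[
E_\zeta=\vp(\zeta)a_0(\zeta)^2W(\Psi(\zeta)),\qquad|E_\zeta|=r_\zeta .
\]
By Lemma \ref{WLem}(e), there is a unique $\Phi_0(\zeta)$ orthogonal to $\Psi(\zeta)$ such that
\[
\vp(\zeta)a_0(\zeta)^2\Lambda_{\Psi(\zeta)}(\Phi_0(\zeta))=Q_\zeta(E_\zeta,E_\zeta).
\]
It is continuous in $\zeta$.
Since $|\vp|a_0^2|\Psi|^2$ is comparable to $r_\zeta$, we have $|\Phi_0|\le Cr_\zeta|Q_\zeta||\Psi|$.
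For $|Z|\le1$, put
\[
V_\zeta(Z)=\vp(\zeta)a_0(\zeta)^2\,W\big(\Psi(\zeta)+Z\Phi_0(\zeta)\big).
\]
If $\kappa_0$ is small, then
\begin{equation}\label{VExp}
V_\zeta(Z)=E_\zeta+O(\kappa r_\zeta),\qquad
\nu_\zeta\cdot V_\zeta(Z)=Q_\zeta(E_\zeta,E_\zeta)Z+O(\kappa|Q_\zeta|r_\zeta^2),
\end{equation}
with constants depending only on $F$.

Using Remark \ref{Laurent}, we approximate $a_0$ and $\Phi_0$ by Laurent polynomials $a$ and $\Phi$.
We can arrange that on some annulus $\mathcal A=\{t_*\le|z|\le1\}$, with $t_*\ge\frac12$,
\begin{gather}
a\ne0,\qquad\det(\Psi,\Phi)\ne0,\qquad|\Phi|\le C\kappa|\Psi|\le\tfrac16|\Psi|, \label{aPhi}\\
\big|\vp(z)a(z)^2W(\Psi(z)+Z\Phi(z))-V_{z/|z|}(Z)\big|<\eta'\quad\text{for }|Z|\le1. \label{VApprox}
\end{gather}

\smallskip
\noindent\emph{The new polynomials.}
Following the spinor construction of \cite{AF15}, set
\[
P=\sqrt{2n+1}\,a(z)z^n,\qquad Z=z^{2n+1},\qquad\Psi_n=(1+P)\Psi+PZ\Phi .
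\]
Note that $P^2\,dz=a^2\,dZ$.
For large $n$, $\Psi_n$ is a polynomial, and $\Psi_n\to\Psi$ locally uniformly in $D$.
The functions $1+P$ and $PZ$ have no common zero in $\mathcal A$.
By \eqref{aPhi}, $\Psi_n$ therefore has no zero in $\ol D$ when $n$ is large.

Next we estimate $\Psi_n^\#$ on $\mathcal A$.
Where $P\ne-1$, we have $\Psi_n=(1+P)(\Psi+k\Phi)$, with
\[
k=\frac{PZ}{1+P},\qquad k'=\frac{PZ'}{1+P}+\frac{ZP'}{(1+P)^2}.
\]
Since $|\Psi+k\Phi|\ge(1+|k|)/C_1$, it follows that
\begin{equation}\label{sharp}
\Psi_n^\#\le C_1+\frac{|k'|\,|\det(\Psi,\Phi)|}{|\Psi+k\Phi|^2}.
\end{equation}
For large $n$ we also have $|P'|\le3n|P|$ and $|Z'|\le6n|Z|$ on $\mathcal A$.

Let $\mathcal B=\{z\in\mathcal A:|1+P|<\frac12\}$.
On $\mathcal A\setminus\mathcal B$ we have $|P|\le3|1+P|$, so $|k|\le3$ and $|k'|\le36n|Z|$.
By \eqref{aPhi} and \eqref{sharp},
\begin{equation}\label{offB}
\Psi_n^\#\le C_1+C\kappa\,n|z|^n\quad\text{on }\mathcal A\setminus\mathcal B .
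\end{equation}
On $\mathcal B$ we have $\frac12<|P|<\frac32$, and hence $C_1^{-1}\le n|Z|\le C_1$.
Thus $|k|\ge(C_1n|1+P|)^{-1}$ and $|k'|\le C_1|1+P|^{-2}$ there.
We conclude that
\begin{equation}\label{onB}
\Psi_n^\#\le\frac{C_1}{|1+P|^2+n^{-2}}
\quad\text{and}\quad
\Big|1-|z|-\frac{\log n}{2n}\Big|\le\frac{C_1}n\quad\text{on }\mathcal B .
\end{equation}

Let $z_j$ be the zeros of $1+P$ in $\mathcal A$.
Uniformly for $z\in\mathcal B$ and $|\lambda|\le5$,
\[
P\big(z(1+\lambda/n)\big)=P(z)\exp(\lambda)+o(1).
\]
The function $1+P(z)\exp(\lambda)$ has exactly one zero in $|\lambda|\le5$.
This zero has modulus at most $\log2$, and the function is uniformly bi-Lipschitz on $|\lambda|\le1$.
By Rouch\'e's theorem and Cauchy's estimates, for large $n$ the $z_j$ are at mutual distances at least $1/n$.
For the same reason, every $z\in\mathcal B$ lies within $1/n$ of some $z_j$ and satisfies $|1+P(z)|\ge cn|z-z_j|$.
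By \eqref{onB},
\begin{equation}\label{bubbles}
\Psi_n^\#\le C_1\sum_jb_j\ \text{ on }\mathcal B,\qquad
b_j(z)=\frac{n^{-2}}{|z-z_j|^2+n^{-4}}\,\mathbf 1_{\{|z-z_j|\le1/n\}} .
\end{equation}

\smallskip
\noindent\emph{The correction.}
The convolution of $b_j$ with $1/|z|$ is largest at $z_j$, where it is at most $\pi^2$.
Also, $\int b_j\le Cn^{-2}\log n$.
By \eqref{KBd}, we get
\[
\cI[b_j]\le C\ \text{ on }\ol D,\qquad
\cI[b_j](z)\le\frac{C\log n}{n^2|z-z_j|}\ \text{ if }|z-z_j|\ge\frac2n .
\]
The $z_j$ are $1/n$-separated and lie in an annulus of width $C_1/n$.
So, for any $z$, only a bounded number of them lie within $2/n$ of $z$, and the sum of $|z-z_j|^{-1}$ over the others is at most $C_1n\log n$.
Consequently, $\cI[\sum b_j]\le C_1$ on $\ol D$, and $\cI[\sum b_j]\le C_1n^{-1}\log^2n$ outside an annulus
\[
\mathcal E_n=\Big\{z:\Big|1-|z|-\frac{\log n}{2n}\Big|\le\frac{C_1}n\Big\}.
\]

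From \eqref{offB}, \eqref{bubbles} and the convergence of $\Psi_n$, we have
\[
|\beta_{\Psi_n}-\beta_\Psi|\le f_n+C\kappa\,n|z|^n+C_1\sum_jb_j\quad\text{in }D,
\]
where the $f_n$ are uniformly bounded and tend to $0$ pointwise.
Lemmas \ref{kernel} and \ref{sim} now provide data $(\Psi_n,\vp\exp(s_n))$ with $s_n\to0$ locally uniformly in $D$ and, for large $n$,
\begin{equation}\label{sFinal}
|s_n|\le C_1\ \text{ on }\ol D,\qquad|s_n|\le C\kappa\ \text{ on }\ol D\setminus\mathcal E_n .
\end{equation}
Let $Y_n\in\cD$ have these data, with $Y_n(0)=X(0)$.
Then $Y_n\to X$ in $C^1_{\rm loc}(D)$.

\smallskip
\noindent\emph{Integration along radii.}
By homogeneity, $W$ extends to a $C^1$ map on $\C^2$ with $|DW(\Psi)|\le C|\Psi|$.
Since $\Psi_n=P(\Psi+Z\Phi)+\Psi$, we obtain
\[
\big|W(\Psi_n)-P^2W(\Psi+Z\Phi)\big|\le C_1(1+|P|)\quad\text{on }\mathcal A .
\]
The integral of $|P|$ along a radius of $\mathcal A$ is at most $C_1n^{-1/2}$.
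So for $t_*\le t_1\le t\le1$, by \eqref{Xz} and \eqref{sFinal},
\begin{equation}\label{radial}
\Big|Y_n(t\zeta)-Y_n(t_1\zeta)-2\re\int_{t_1\zeta}^{t\zeta}\exp(s_n)\,\vp\,a^2\,W(\Psi+Z\Phi)\,dZ\Big|\le C_1\big(1-t_1+n^{-1/2}\big),
\end{equation}
where $C_1$ does not depend on $t_1$.
Fix $t_1>\max(t_0,t_*)$ so close to $1$ that $C_1(1-t_1)<\eta'$ and $|X(t_1\zeta)-X(\zeta)|<\eta'$ for all $\zeta$.

Let $\tilde s_n$ equal $s_n$ outside $\mathcal E_n$ and $0$ on $\mathcal E_n$, so that $|\tilde s_n|\le C\kappa$.
On each radius the measure $|dZ|$ has total mass $1$.
It gives mass at most $C_1/n$ to $\mathcal E_n$, and mass $t_1^{2n+1}$ to $D_{t_1}$.
In \eqref{radial} we first replace $s_n$ by $\tilde s_n$, at a cost $o(1)$.
We then use \eqref{VApprox}, at a cost $C\eta'$.
Finally, we extend the integral to the origin, at a cost $o(1)$.
For large $n$, uniformly in $\zeta$ and $t\in[t_1,1]$, this gives
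\[
|Y_n(t\zeta)-X(\zeta)-w-h\nu_\zeta|\le C\eta',
\]
where $w\in\nu_\zeta^\perp$ and $h\in\R$ are defined by
\[
w+h\nu_\zeta=2\re\int_0^{t\zeta}\exp(\tilde s_n)\,V_\zeta(Z)\,dZ .
\]
As in \eqref{radial}, the limits of integration refer to the variable $z$.
Choosing $\eta'<\eta/C$ and $Y=Y_n$ with $n$ large, we obtain \eqref{close} and \eqref{model}.

It remains to check \eqref{saddle} and \eqref{rim}.
Let $Z_*=(t\zeta)^{2n+1}$ and $w_*=2\re(E_\zeta Z_*)$.
By \eqref{VExp},
\begin{equation}\label{wh}
w=w_*+O(\kappa r_\zeta),\qquad h=\re\big(Q_\zeta(E_\zeta,E_\zeta)Z_*^2\big)+O(\kappa|Q_\zeta|r_\zeta^2).
\end{equation}
By Lemma \ref{WLem}(b), $\re E_\zeta$ and $\im E_\zeta$ are orthogonal and of equal length for the inner product $A(\nu_\zeta)^{-1}$.
This has two consequences.
First, $|w_*|$ is comparable to $r_\zeta|Z_*|$.
Second, $Q_\zeta(E_\zeta,\ol{E_\zeta})$ is a multiple of $\tr(A(\nu_\zeta)Q_\zeta)=0$, so that
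\[
\tfrac12Q_\zeta(w_*)=\re\big(Q_\zeta(E_\zeta,E_\zeta)Z_*^2\big).
\]
Now \eqref{wh} gives \eqref{saddle}.
If $t=1$, then $|Z_*|=1$, and \eqref{rim} follows provided $\kappa_0$ is small.
\end{proof}

The general case is a combination of the two lemmas.

\begin{proof}[Proof of Theorem \ref{deform}]
Apply Lemma \ref{turn} with a small parameter $\eta'$, and let $\tilde\nu_\zeta$ be the boundary normal of the resulting disc $\tilde X$.
Let $O_\zeta$ be the rotation of least angle that takes $\tilde\nu_\zeta$ to $\nu_\zeta$.
With $\hat A(\nu)=A(\nu)+\nu\otimes\nu$, put
\[
M_\zeta=\hat A(\nu_\zeta)^{1/2}\,O_\zeta\,\hat A(\tilde\nu_\zeta)^{-1/2}.
\]
Then $M_\zeta$ maps $\tilde\nu_\zeta$ to $\nu_\zeta$ and $\tilde\nu_\zeta^\perp$ to $\nu_\zeta^\perp$.
Moreover, $M_\zeta A(\tilde\nu_\zeta)M_\zeta^T=A(\nu_\zeta)$ and $|M_\zeta-I|\le C\eta'$.
So the forms $\tilde Q_\zeta=Q_\zeta\circ M_\zeta$ on $\tilde\nu_\zeta^\perp$ satisfy $\tr(A(\tilde\nu_\zeta)\tilde Q_\zeta)=0$ and $|\tilde Q_\zeta|\le2|Q_\zeta|$.

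After halving $\kappa_0$, we may apply Lemma \ref{tangent} to $\tilde X$ and $(\tilde\nu_\zeta,r_\zeta,\tilde Q_\zeta)$, with parameters $2\kappa$ and $\eta'$.
This gives $Y$ and $t_1$, and a pair $(\tilde w,h)$ for each point $t\zeta$.
Set $w=M_\zeta\tilde w$. Then
\[
Q_\zeta(w)=\tilde Q_\zeta(\tilde w),\qquad|(w+h\nu_\zeta)-(\tilde w+h\tilde\nu_\zeta)|\le C\eta'r_\zeta .
\]
For $\eta'$ small, \eqref{close}--\eqref{rim} follow with a larger value of $C_0$.
\end{proof}

\section{The proofs of Theorem \ref{half} and Corollary \ref{even}}\label{halfProof}

When $A(e)$ and $A(-e)$ are proportional, one barrier serves for both orientations.
It takes the place of the catenoid in \cite{HM90}.

\begin{proof}[Proof of Theorem \ref{half}]
Let $\Sigma$ be the surface.
We may assume that $e=e_3$ and $\inf_\Sigma x_3=0$.
By \eqref{restr}, $x_3$ solves a linear elliptic equation on $\Sigma$.
If it vanishes somewhere, then it vanishes identically by the strong maximum principle.
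In that case $\Sigma$ is the plane $\{x_3=0\}$, by properness.

Suppose instead that $x_3>0$ on $\Sigma$.
Let $q(x')=(A(e_3)^{-1}x'\cdot x')^{1/2}$, and let $f=\log\log q$ on $\{q\ge3\}$.
The hypothesis gives, for both signs,
\begin{equation}\label{loglog}
\tr\big(A(\pm e_3)D^2f\big)\le-\frac c{q^2\log^2q},\qquad|Df|\,|D^2f|\le\frac C{q^3\log^2q}.
\end{equation}
By properness, there is $b>0$ such that $x_3\ge2b$ on $\Sigma\cap\{q\le3\}$.
Choose a point $p\in\Sigma$ with $x_3(p)<b$, and let $\delta>0$ satisfy $\delta f(p)<b$.
The function $x_3+\delta f$ is positive and proper on $\Sigma\cap\{q\ge3\}$.
It is at least $2b$ where $q=3$, and it is less than $2b$ at $p$.
So it attains its minimum at a point with $q>3$.

At that point $\nu$ is parallel to $e_3+\delta Df$, so $|\nu\mp e_3|\le C\delta|Df|$ for one of the signs.
By \eqref{restr} and \eqref{loglog},
\[
0\le\tr\big(A(\nu)D^2f\big)\le\frac{-c+C\delta}{q^2\log^2q}.
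\]
This is impossible when $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{even}]
If $F$ is even up to a linear term, then $A(-e)=A(e)$ for all $e$, and Theorem \ref{half} applies.

Conversely, suppose that the conclusion of Theorem \ref{half} holds in every direction, and let $\tilde F(x)=F(-x)$.
By Theorem \ref{counter}, $D^2\tilde F=\lambda D^2F$ on $\R^3\setminus\{0\}$ for some smooth positive function $\lambda$.
The symmetry of third derivatives gives
\[
\del_k\lambda\,\del_{ij}F=\del_j\lambda\,\del_{ik}F .
\]
At a point where $D\lambda\ne0$, every row of $D^2F$ would be parallel to $D\lambda$.
But $D^2F$ has rank two by \eqref{ellip}, so $\lambda$ is constant.
Since $\lambda(x)\lambda(-x)=1$, we have $\lambda=1$.
Hence $F-\tilde F$ is linear, and $F=\frac12(F+\tilde F)+\frac12(F-\tilde F)$ is the required decomposition.
\end{proof}

\begin{rem}
The construction gives no control of self-intersections.
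We do not know whether Theorem \ref{counter} has an analogue for properly embedded surfaces.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ADFL19}
A.~Alarc\'on, B.~Drinovec Drnov\v sek, F.~Forstneri\v c, and F.~J.~L\'opez,
\emph{Minimal surfaces in minimally convex domains},
Trans. Amer. Math. Soc. \textbf{371} (2019), 1735--1770.

\bibitem{AF15}
A.~Alarc\'on and F.~Forstneri\v c,
\emph{The Calabi--Yau problem, null curves, and Bryant surfaces},
Math. Ann. \textbf{363} (2015), 913--951.

\bibitem{AL12}
A.~Alarc\'on and F.~J.~L\'opez,
\emph{Minimal surfaces in $\R^3$ properly projecting into $\R^2$},
J. Differential Geom. \textbf{90} (2012), 351--381.

\bibitem{B10}
M.~Bergner,
\emph{A halfspace theorem for proper, negatively curved immersions},
Ann. Global Anal. Geom. \textbf{38} (2010), 191--199.

\bibitem{CL23}
O.~Chodosh and C.~Li,
\emph{Stable anisotropic minimal hypersurfaces in $\R^4$},
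Forum Math. Pi \textbf{11} (2023), e3; arXiv:2206.06394.

\bibitem{DR26}
A.~De Rosa,
\emph{Lectures on existence and regularity of anisotropic minimal surfaces},
arXiv:2608.10275.

\bibitem{DMYZ}
W.~Du, C.~Mooney, Y.~Yang, and J.~Zhu,
\emph{A half-space Bernstein theorem for anisotropic minimal graphs},
arXiv:2312.07519.

\bibitem{GS56}
D.~Gilbarg and J.~Serrin,
\emph{On isolated singularities of solutions of second order elliptic differential equations},
J. Analyse Math. \textbf{4} (1955/56), 309--340.

\bibitem{GT01}
D.~Gilbarg and N.~S.~Trudinger,
\emph{Elliptic Partial Differential Equations of Second Order},
Springer, Berlin, 2001.

\bibitem{HM90}
D.~Hoffman and W.~H.~Meeks III,
\emph{The strong halfspace theorem for minimal surfaces},
Invent. Math. \textbf{101} (1990), 373--377.

\bibitem{J61}
H.~B.~Jenkins,
\emph{On two-dimensional variational problems in parametric form},
Arch. Rational Mech. Anal. \textbf{8} (1961), 181--206.

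\bibitem{JX80}
L.~P.~Jorge and F.~Xavier,
\emph{A complete minimal surface in $\R^3$ between two parallel planes},
Ann. of Math. (2) \textbf{112} (1980), 203--206.

\bibitem{M13}
L.~Mazet,
\emph{A general halfspace theorem for constant mean curvature surfaces},
Amer. J. Math. \textbf{135} (2013), 801--834.

\bibitem{ST95}
R.~Sa Earp and E.~Toubiana,
\emph{Sur les surfaces de Weingarten sp\'eciales de type minimal},
Bol. Soc. Brasil. Mat. \textbf{26} (1995), 129--148.

\bibitem{V62}
I.~N.~Vekua,
\emph{Generalized Analytic Functions},
Pergamon Press, Oxford, 1962.

\bibitem{W91}
B.~White,
\emph{Existence of smooth embedded surfaces of prescribed genus that minimize parametric even elliptic functionals on $3$-manifolds},
J. Differential Geom. \textbf{33} (1991), 413--443.

\end{thebibliography}

\end{document}
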